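\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}[lemma]{Conjecture}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb R/\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}

\title{Shrinking targets in Host's theorem: from the Cantor measure to all measures of positive entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $p,q\geq2$ be coprime and let $\mu$ be any ergodic $\times p$ invariant measure of positive entropy. We prove that for every $0<\tau<1$ and every sequence $(x_n)$, for $\mu$ almost every $x$,
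$$\#\{1\leq n\leq N:\|q^nx-x_n\|\leq n^{-\tau}\}\sim2\sum_{n=1}^Nn^{-\tau}.$$
Baker proved this for the Cantor measure with $q=2$ and $\tau=0.01$. We also show that there are almost surely infinitely many solutions if and only if $\tau\leq1$. More generally, the divergence half of Velani's conjecture, proved by Chow and Yu for missing digit measures, holds for every such $\mu$. The convergence half holds whenever the digits of $\mu$ are exponentially hard to predict.
\end{abstract}

\section{Introduction}

Mahler \cite{Mah} asked how closely the points of the middle third Cantor set $C$ can be approximated by rationals. If the denominators are required to be powers of $2$, this becomes a shrinking target problem. For an integer $q\geq2$ write $T_q(x)=qx\bmod1$. Given $\psi:\N\to[0,1/2]$ and a sequence of centres $\mathbf x=(x_n)$ in $\T$, put
$$W_q(\psi,\mathbf x):=\{x\in\T:\|q^nx-x_n\|\leq\psi(n)\text{ for infinitely many }n\},$$
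$$R(x,N):=\#\{1\leq n\leq N:\|q^nx-x_n\|\leq\psi(n)\},\qquad\Psi(N):=2\sum_{n=1}^N\psi(n).$$
Here $\|\cdot\|$ is the distance to the nearest integer. For Lebesgue almost every $x$, the count $R(x,N)$ is bounded if $\Psi$ is bounded and is asymptotic to $\Psi(N)$ otherwise \cite{Phi}.

The natural measure $\mu_C$ on $C$ is $T_3$ invariant, so Furstenberg's $\times2\times3$ principle suggests that its typical points behave under $T_2$ like Lebesgue typical points. For a target of fixed size this is true in great generality. Host \cite{Host} proved that if $p$ and $q$ are coprime, and $\mu$ is $T_p$ invariant and ergodic with positive entropy, then $\mu$ almost every $T_q$ orbit equidistributes. Hochman and Shmerkin \cite{HS} relaxed coprimality to multiplicative independence, and related effective results appear in \cite{BLMV}. With Host's theorem as motivation, Baker \cite{Bak} stated the following conjecture. The case where $\psi$ is monotonic and $\mathbf x=\mathbf 0$ is due to Velani.

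\begin{conjecture}\label{conj}
The measure $\mu_C(W_2(\psi,\mathbf x))$ equals $0$ if $\sum\psi(n)<\infty$, and equals $1$ otherwise.
\end{conjecture}

The first results were those of Allen, Chow and Yu \cite{ACY}. Baker then reached a polynomial rate.

\begin{thm}[\cite{Bak}]\label{bakerthm}
Let $q=2$ and $\psi(n)=n^{-0.01}$ for large $n$. For any $\mathbf x$ we have $R(x,N)\sim\Psi(N)$ for $\mu_C$ almost every $x$.
\end{thm}

For $\psi(n)=n^{-\tau}$, Dai, Li, Wang and Wu \cite{DLWW} extended this asymptotic to $\tau<0.052\ldots$, and improved the convergence result of \cite{ABCY}. Bandi \cite{Ban} obtained full measure for $\tau<0.184\ldots$ and zero measure for $\tau>1.369\ldots$, and remarked that the method adapts to counting. Chow and Yu then settled Velani's conjecture. In dimension one their result is the following.

\begin{thm}[\cite{CY}]\label{cythm}
Let $p\geq3$ be a prime not dividing $q$, let $\mu$ be a missing digit measure in base $p$, and let $\psi$ be non-increasing. Then $\mu(W_q(\psi,\mathbf 0))$ equals $0$ if $\sum\psi(n)<\infty$, and equals $1$ otherwise.
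\end{thm}

All of these works use the product formula for the Fourier transform of a measure with independent digits. Host's theorem assumes no independence, and no rate of mixing. We show that its hypotheses also suffice for shrinking targets.

\emph{From now on $p,q\geq2$ are coprime, and $\mu$ is a $T_p$ invariant ergodic probability measure with entropy $h>0$.}

\begin{thm}\label{main}
For every $\epsilon>0$ there exists $c>0$ such that, for any $\psi$ and $\mathbf x$, for $\mu$ almost every $x$ we have
$$R(x,N)=\Psi(N)+O\big(N^{-c}\Psi(N)+N^{\epsilon}\big).$$
\end{thm}

Our second theorem concerns the critical range, where $\Psi$ grows slowly or is bounded. Extend the base $p$ digits of a $\mu$ distributed point to a stationary sequence $(a_i)_{i\in\Z}$, let $\cP$ be the $\sigma$-algebra generated by $(a_i)_{i\leq0}$, and put
$$\kappa(k):=\int\max_{u}\mu(a_1\ldots a_k=u\mid\cP)\,d\mu .$$
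This is the chance of guessing the next $k$ digits from the past. Positive entropy implies that $\kappa(k)\to0$.

\begin{thm}\label{zeroone}
Let $\psi$ and $\mathbf x$ be arbitrary.
\begin{enumerate}
\item If $\sum\min\{\psi(n),n^{-\epsilon}\}=\infty$ for some $\epsilon>0$, then $\mu(W_q(\psi,\mathbf x))=1$.
\item If $\sum n^{\epsilon}\psi(n)<\infty$ for some $\epsilon>0$, then $\mu(W_q(\psi,\mathbf x))=0$.
\item Suppose that $\kappa(k)$ decays exponentially. If $\sum\psi(n)<\infty$ and $\psi(n)=O(n^{-\epsilon})$ for some $\epsilon>0$, then $\mu(W_q(\psi,\mathbf x))=0$.
\end{enumerate}
\end{thm}

Together these theorems give the zero-one law for every power function, and extend Theorem \ref{bakerthm} to every exponent below the critical one.

\begin{cor}
Let $\tau>0$ and let $\mathbf x$ be arbitrary. For $\mu$ almost every $x$, the inequality $\|q^nx-x_n\|\leq n^{-\tau}$ has infinitely many solutions if $\tau\leq1$, and finitely many if $\tau>1$. If $\tau<1$, the number of solutions with $n\leq N$ is asymptotic to $2\sum_{n\leq N}n^{-\tau}$.
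\end{cor}

A non-increasing summable sequence is $o(1/n)$. Applying this to $\psi(n)$ and to $\min\{\psi(n),n^{-1/2}\}$ gives the next statement, which contains Theorem \ref{cythm}.

\begin{cor}
Let $\psi$ be non-increasing and let $\mathbf x$ be arbitrary. If $\sum\psi(n)=\infty$ then $\mu(W_q(\psi,\mathbf x))=1$. If $\sum\psi(n)<\infty$ and $\kappa(k)$ decays exponentially, then $\mu(W_q(\psi,\mathbf x))=0$.
\end{cor}

Taking the targets to be $[0,q^{-\lfloor\tau\log_qn\rfloor}]$ gives the sharp form of a corollary in \cite{Bak}.

\begin{cor}
Let $\tau>0$. For $\mu$ almost every $x$, there are infinitely many $n$ for which the $n$th base $q$ digit of $x$ is followed by $\lfloor\tau\log_qn\rfloor$ zeros if and only if $\tau\leq1$.
\end{cor}

We expect Conjecture \ref{conj} to hold for every $\mu$ of positive entropy, but we do not prove this. For non-increasing $\psi$, what remains is to remove the assumption on $\kappa$ from part 3. We also do not treat bases with a common factor.

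Like Host, we fix all but the first $O(\log N)$ digits of $x$. The conditional law of those digits is at most $N^{o(1)}$ times a product of boundedly many block measures. Any estimate for the product that saves a power of $N$ therefore passes to $\mu$. To obtain such an estimate we show that each block has Fourier decay outside a sparse set of frequencies, and that the frequencies $lq^n+l'q^m$ mostly avoid this set. This two-step pattern also appears in \cite{BKS}. The first step is in the spirit of \cite{Kha,LMP,Tsu}. The second adapts the method of resultants and product sets of Bourgain, Garaev, Konyagin and Shparlinski \cite{BGKS1,BGKS2}. This proves Theorem \ref{main} in Section 2. In Section 3 we reach the critical range by resampling digits, at a cost measured by a telescoping sum of conditional entropies.\\

\noindent\textbf{Notation.} The constants in $\ll$, $\asymp$ and $O(\cdot)$ may depend on any fixed data, but not on $N$. We write $e(\theta)=e^{2\pi i\theta}$, and $|A|$ for Lebesgue measure. Arcs of $\T=[0,1)$ may be points or the whole circle. We also use $\mu$ for the law of $(a_i)_{i\in\Z}$, and $T$ for the shift, so that $T^jx=\sum_{i\geq1}a_{i+j}p^{-i}$ for $j\in\Z$. We abbreviate $a_i\ldots a_j$ to $a_i^j$. The probability of a word $w$ is $\mu[w]$, and $\mu(a_i^j\mid\cdot)$ is the conditional probability of the word that actually occurs. Words of length $L$ are identified with integers in $[0,p^L)$.

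\section{Proof of Theorem \ref{main}}

We first construct the product measure and bound its Fourier transform. We then deduce moment estimates for a class of test functions wide enough for both theorems, and finally apply these to arcs.

\subsection{Preliminary lemmas}

By the chain rule and the ergodic theorem, almost surely
\begin{equation}\label{smb}
-\frac1k\log\mu(a_1^k\mid\cP)\to h\qquad\text{and}\qquad-\frac1k\log\mu(a_1^k\mid a_{k+1}^\infty)\to h .
\end{equation}
In particular $\kappa(k)^2\leq\int\sum_u\mu(a_1^k=u\mid\cP)^2\,d\mu=\int\mu(a_1^k\mid\cP)\,d\mu\to0$.

For each $\alpha\in(0,1)$ fix $k_\alpha$ with $4\kappa(k_\alpha)<\alpha$. Let $\cW_L(\alpha)$ be the set of words $w$ of length $L$ with $\mu[w]>0$ such that, for all but at most $\alpha L$ values $0\leq j<L$,
\begin{equation}\label{spread}
\mu[w_1^ju]\leq\tfrac14\mu[w_1^j]\quad\text{for every word $u$ of length $k_\alpha$.}
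\end{equation}
Given $\alpha,\alpha'\in(0,1)$ and $D,L\in\N$, put $P=p^L$ and $K=DL$. Let $\nu$ be the measure on $\Z$ that gives mass $\mu[w]$ to each $w\in\cW_L(\alpha)\cap\cW_L(\alpha')$, and no mass to other integers. For $y\in[0,1)$ let $\sigma_y$ be the image of $\nu^{\otimes D}$ under
$$(w_1,\ldots,w_D)\mapsto\sum_{i=1}^Dw_iP^{-i}+P^{-D}y .$$
These measures have mass at most $1$. With $\hat\nu(\theta)=\sum_w\nu(w)e(w\theta)$, we have
\begin{equation}\label{Phi}
\Big|\int e(\xi x)\,d\sigma_y\Big|=\Phi(\xi):=\prod_{i=1}^D|\hat\nu(\xi/P^i)|\qquad(\xi\in\Z).
\end{equation}

\begin{lemma}\label{dom}
Fix $\alpha,\alpha',D$ and $\eta>0$. There are sets $G^L\subset[0,1)$ such that
\begin{equation}\label{domineq}
\int_{G^L}F\,d\mu\leq P^\eta\iint F\,d\sigma_y\,d\mu(y)
\end{equation}
for every measurable $F\geq0$, and such that almost surely, for all large $L$, we have $T^{-j}x\in G^L$ for all $0\leq j\leq L$.
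\end{lemma}

\begin{proof}
Let $G^L$ be the set on which
$$\mu(a_1^K\mid a_{K+1}^\infty)\leq P^\eta\prod_{i=0}^{D-1}\nu\big(a_{iL+1}^{(i+1)L}\big).$$
Conditioning on $y=T^Kx$ gives \eqref{domineq}. For the second claim, recall that for integrable $g$, almost surely $\sum_{m\leq j<m'}g\circ T^j=(m'-m)\int g\,d\mu+o(L)$ uniformly for $-K-L\leq m\leq m'\leq K+L$. We use this three times.

First, by the chain rule, $-\log\mu(a_{m+1}^{m+K}\mid a_{m+K+1}^\infty)=hK+o(L)$ for $-L\leq m\leq0$.

Second, let $B$ be the event that $\max_u\mu(a_1^{k_\alpha}=u\mid a_{1-j}^0)>1/4$ for some $j\geq0$. This maximum is at most the conditional expectation of $\max_u\mu(a_1^{k_\alpha}=u\mid\cP)$ given $a_{1-j}^0$. Doob's maximal inequality therefore gives $\mu(B)\leq4\kappa(k_\alpha)<\alpha$. Taking $g=\one_B$, we see that for large $L$ every word $a_{m+1}^{m+L}$ with $|m|\leq K$ lies in $\cW_L(\alpha)$. The same holds for $\alpha'$.

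Third, we follow the usual proof of the Shannon--McMillan--Breiman theorem. Put $g_j=-\log\mu(a_1\mid a_{1-j}^0)$ and $g_r^*=\sup_{j\geq r}g_j$. The function $g_0^*$ is integrable \cite{Chu}, so $\int g_r^*\,d\mu\to h$ by martingale convergence. For fixed $r$ and $|m|\leq K$,
$$-\log\mu[a_{m+1}^{m+L}]\leq\sum_{j<r}g_0^*\circ T^{m+j}+\sum_{j<L}g_r^*\circ T^{m+j}=L\int g_r^*\,d\mu+o(L).$$
Choosing $r$ with $D(\int g_r^*\,d\mu-h)<\eta\log p$ completes the proof.
\end{proof}

We will use the Kolmogorov--Rogozin inequality \cite{Ess} in the following form. Suppose that at least $t/2$ of a finite family of independent real random variables give mass at most $1/2$ to every closed interval of length $\lambda$. Then their sum gives mass $O(t^{-1/2})$ to every such interval, with an absolute constant.

\begin{lemma}\label{flat}
For every $\epsilon\in(0,1)$ there exist $\alpha,\delta\in(0,1)$ such that the following holds for large $L$. If $\nu$ is the restriction of $w\mapsto\mu[w]$ to any subset of $\cW_L(\alpha)$, then
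$$\cD:=\Big\{0\leq d<P:\max_{d/P\leq\theta\leq(d+1)/P}|\hat\nu(\theta)|>P^{-\delta}\Big\}$$
has at most $P^\epsilon$ elements.
\end{lemma}

\begin{proof}
Put $\alpha=\epsilon/16$. Let $k\geq k_\alpha$ be a large constant and $t=p^{2k}$. We claim that
\begin{equation}\label{linf}
\nu^{*t}(z)\leq P^{-1+\epsilon/2}\qquad(z\in\Z).
\end{equation}
Let $X_1,\ldots,X_t$ be independent with law $\mu$. Let $E$ be the event that each $\lfloor PX_i\rfloor$ lies in $\cW_L(\alpha)$ and $\sum_i\lfloor PX_i\rfloor=z$. Then $\nu^{*t}(z)\leq\mathbb P(E)$.

Let $\cF_j$ be generated by the first $j$ digits of all the $X_i$. Call $j$ \emph{active} if the first $j$ digits of $X_i$ satisfy \eqref{spread} for at least $t/2$ values of $i$. On $E$, at most $2\alpha L$ values $j<L$ are inactive. So for large $L$, some residue class modulo $k$ contains at least $(1-3\alpha)L/k$ active values $j\leq L-2k$. Put
$$Y_j=\sum_{i=1}^t\sum_{m=1}^ka_{j+m}(X_i)p^{-m},\qquad M_j=\mathbb E(Y_j\mid\cF_j),\qquad z_j=p^{j-L}z-\sum_{i=1}^t\lfloor p^jX_i\rfloor .$$
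On $E$ we have $|Y_j+p^{-k}Y_{j+k}-z_j|\leq tp^{-2k}=1$ for $j\leq L-2k$. Consider the $\cF_{j+k}$ measurable events
$$A_j=\{j\text{ is active and }|Y_j+p^{-k}M_{j+k}-z_j|\leq k+1\},\qquad B_j=\{|Y_j-M_j|>kp^k\}.$$
On $E$, for each active $j\leq L-2k$, either $A_j$ or $B_{j+k}$ occurs.

Hoeffding's inequality \cite{Hoe} gives $\mathbb P(B_j\mid\cF_j)\leq2e^{-2k^2}$. Given $\cF_j$, the variable $Y_j+p^{-k}M_{j+k}$ is a sum of $t$ independent variables in $[0,1)$. The expansion of the $i$th begins with the digits $a_{j+1}^{j+k}$ of $X_i$. If $j$ is active, at least half of these variables give mass at most $1/2$ to each closed interval of length $p^{-k_\alpha}$. Hence $\mathbb P(A_j\mid\cF_j)\ll kp^{k_\alpha-k}$, with an absolute constant.

Put $\rho=p^{-(1-\alpha)k}$. Fix $k$ so large that $\mathbb P(A_j\mid\cF_j)\leq\rho$, $\mathbb P(B_j\mid\cF_j)\leq\rho^2$ and $3\leq p^{\alpha k}$. For each residue $r$, the product
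$$\prod_{\substack{0\leq j\leq L-k\\ j\equiv r\bmod k}}\big(1+\rho^{-1}\one_{A_j}+\rho^{-2}\one_{B_j}\big)$$
has expectation at most $3^{L/k}\leq P^\alpha$. Its $j$th factor is at least $\rho^{-\one_{A_j}-\one_{B_j}}$. So on $E$, one of these $k$ products is at least $\rho^{-(1-3\alpha)L/k}\geq P^{1-4\alpha}$. Markov's inequality gives $\mathbb P(E)\leq kP^{-1+5\alpha}$, which proves \eqref{linf}.

There are at least $\#\cD/3$ points $\theta$, separated by $1/P$ modulo $1$, at which $|\hat\nu(\theta)|>P^{-\delta}$. As $\nu^{*t}$ is supported in $[0,tP)$, the large sieve inequality \cite{Mon1} gives
$$\tfrac13\#\cD\,P^{-2t\delta}\leq(tP+P)\sum_z\nu^{*t}(z)^2\leq(t+1)P^{\epsilon/2}.$$
The lemma follows with $\delta=\epsilon/(8t)$.
\end{proof}

The next lemma is a version of a product set estimate from \cite{BGKS1}. We give a short proof.

\begin{lemma}\label{prod}
Let $s\in\N$ and $\eta>0$, and let $B$ be large in terms of $s$ and $\eta$. Let $G$ be a set of non-zero elements of a number field of degree at most $s$, each of absolute multiplicative Weil height at most $B$. Then the products $g_1\cdots g_s$ with $g_i\in G$ take at least $B^{-\eta}(\#G)^s$ values.
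\end{lemma}

\begin{proof}
Write $(g)=\mathfrak a\mathfrak b^{-1}$ with $\mathfrak a,\mathfrak b$ coprime integral ideals, and let $M(g)$ be the norm of $\mathfrak{ab}$. Then $M(g^{-1})=M(g)$, the integer $M(gg')$ divides $M(g)M(g')$, and $M\leq B^{2s}$ on $G$.

Each value of $M$ is taken at most $B^{o(1)}$ times on $G$, uniformly in the field. Indeed, the divisor bound leaves $B^{o(1)}$ choices for the ideal $(g)$. The logarithms of the moduli of the conjugates of $g$ form a vector lying in one of $O((\log B)^s)$ unit cubes. If two generators of the same ideal give the same cube, their quotient is an algebraic integer whose conjugates have modulus at most $e$, and there are $O_s(1)$ of these.

Let $\theta>0$ be small and put $G_d=\{g\in G:d\mid M(g)\}$. Choose $d$ to maximise $d^\theta\#G_d$. Then $\#G_d\geq B^{-2s\theta}\#G$, and $\#G_{dv}\leq v^{-\theta}\#G_d$ for every $v\in\N$. Put $M'=M/d$ on $G_d$. For fixed $g\in G_d$, summing over the divisors of $M'(g)$ shows that $\gcd(M'(g),M'(g'))>B^\theta$ for a proportion at most $B^{-\theta^2+o(1)}$ of $g'\in G_d$. So in at least half of the tuples in $G_d^s$, all these pairwise greatest common divisors are at most $B^\theta$.

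If such a tuple has product $w$, then $M'(g_1)$ divides $M(w)d^{s-1}\prod_{i>1}M'(g_i)$. It therefore divides $M(w)d^{s-1}v$, where $v=\prod_{i>1}\gcd(M'(g_1),M'(g_i))\leq B^{s\theta}$. Given $w$, this leaves $B^{s\theta+o(1)}$ choices for $g_1$, and likewise for each $g_i$. The number of products is thus at least $(\#G)^sB^{-3s^2\theta-o(1)}$. Take $\theta=\eta/(4s^2)$.
\end{proof}

\begin{lemma}\label{arith}
For every $\epsilon\in(0,1)$ there exists $t\in\N$ with the following property. Let $b\geq1$, let $N$ be large in terms of $b$ and $\epsilon$, and suppose that $N\leq B\leq N^b$ and $p^k\geq B^t$. Then for any $z_1,z_2\in\Z$, there are at most $N^\epsilon$ integers $1\leq n\leq N$ for which
$$lq^n\equiv l_1z_1+l_2z_2\pmod{p^k}$$
has an integer solution with $0<|l|\leq B$ and $|l_1|,|l_2|\leq B$.
\end{lemma}

\begin{proof}
Let $E$ be the set of these $n$, which we may assume is non-empty, and put $s=\lceil2/\epsilon\rceil$. Let $|\cdot|_*$ be the usual non-archimedean absolute value attached to a prime factor of $p$. Then $|q|_*=1$, and $|m|_*\geq1/|m|$ for non-zero integers $m$. Also $|p^k|_*\leq B^{-u}$, where $u=t\log2/\log p$. We take $t$, and hence $u$, large in terms of $s$.

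By symmetry assume that $|z_1|_*\leq|z_2|_*$. The congruence forces $|z_2|_*\geq1/B$. Put $\zeta=z_1/z_2$. For each $n\in E$ choose a solution and set $\phi_n(X)=(l_1X+l_2)/l$. Then
\begin{equation}\label{close}
|\phi_n(\zeta)-q^n/z_2|_*\leq B^{2-u}.
\end{equation}
Suppose that $n_i,n_i'\in E$ and $n_1+\dots+n_s=n_1'+\dots+n_s'$. By \eqref{close}, the polynomial $F=\prod\phi_{n_i}-\prod\phi_{n_i'}$ satisfies $|F(\zeta)|_*\leq B^{s+1-u}$. After clearing denominators its coefficients are integers of size $B^{O(s)}$. So if $F\neq0$, it has a primitive irreducible factor $f\in\Z[X]$ with
$$1\leq\deg f\leq s,\qquad\text{coefficients of size }B^{O(s)},\qquad|f(\zeta)|_*\leq B^{-u/2s}.$$
Consider two factors $f,f'$ obtained in this way, possibly from different $F$. Their resultant is an integer of size $B^{O(s^2)}$. It lies in the ideal $(f,f')$ of $\Z[X]$ and $|\zeta|_*\leq1$, so its absolute value $|\cdot|_*$ is at most $B^{-u/2s}$. For large $u$ it must vanish, and so $f'=\pm f$. Let $\theta$ be a root of this common factor, or $\theta=\sqrt2$ if every $F$ is zero. In either case every $F$ vanishes at $\theta$.

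The numbers $\phi_n(\theta)$ with $n\in E$ are distinct. For if $\phi_n(\theta)=\phi_{n'}(\theta)$, then $\phi_n-\phi_{n'}$ is either zero or a rational multiple of $f$ with denominator at most $B^2$. By \eqref{close} this gives $|q^n-q^{n'}|_*\leq B^{2-u/2s}$. For $n\neq n'$ this contradicts the bound $|q^m-1|_*\gg1/m$, which follows by lifting the exponent.

Thus $G=\{\phi_n(\theta):n\in E\}\setminus\{0\}$ has at least $\#E-1$ elements, all of height $B^{O(s)}$. A product of $s$ of them depends only on $n_1+\dots+n_s$, so there are at most $sN$ such products. Lemma \ref{prod} gives $(\#E-1)^s\leq N^{1+o(1)}$, as required.
\end{proof}

We now combine Lemmas \ref{flat} and \ref{arith}. From here on $L$ is the least integer with $P=p^L\geq N^{30}$, so that $P\leq N^{31}$ for large $N$.

\begin{lemma}\label{fourier}
For every $\epsilon\in(0,1)$ there exist $\alpha,\alpha',D$ and $c_0>0$ such that the following holds for large $N$. There are subsets $\cE$ and $\cE(1),\ldots,\cE(N)$ of $\{1,\ldots,N\}$, each with at most $N^\epsilon$ elements, such that if $m,n\leq N$, $m\notin\cE$ and $n\notin\cE(m)$, then
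$$\sum_{\substack{|l|,|l'|\leq N^4\\(l,l')\neq(0,0)}}\Phi(lq^n+l'q^m)\leq N^{-c_0}.$$
In particular $\sum_{0<|l|\leq N^4}\Phi(lq^m)\leq N^{-c_0}$ for $m\notin\cE$.
\end{lemma}

\begin{proof}
Let $t$ be given by Lemma \ref{arith} for $\epsilon/3$. Apply Lemma \ref{flat} with $\epsilon/(100t)$ to get $\alpha,\delta$, and then with $\delta/8$ to get $\alpha',\delta'$. Both applications cover our measure $\nu$, and the resulting sets $\cD,\cD'$ satisfy
$$(\#\cD)^t\leq N^{\epsilon/3},\qquad(\#\cD')^4\leq P^{\delta/2}.$$
Put $r_0=\lceil1/\delta'\rceil$, $i_r=(2t)^r$, $D=i_{2r_0+2}$ and $Q=16N^8$. For $\xi\in\Z$ define digits $0\leq d_i(\xi)<P$ by $\xi\equiv\sum_{i=1}^Dd_i(\xi)P^{i-1}\pmod{P^D}$. The fractional part of $\xi/P^i$ lies in $[d_i/P,(d_i+1)/P)$, and the pair $(d_i,d_{i-1})$ determines it to within $P^{-2}$.

Call $\xi$ \emph{regular} if
\begin{enumerate}
\item[(a)] at least one of $d_1(\xi),\ldots,d_t(\xi)$ lies outside $\cD$, and
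\item[(b)] there is no congruence $k\xi\equiv v\pmod{P^{ti_r}}$ with $1\leq r\leq2r_0+1$, $1\leq k\leq Q$ and $|v|\leq P^{i_r}$.
\end{enumerate}
For $z\in\Z$ let $\cE_z$ be the set of $n\leq N$ such that $lq^n+l'z$ is not regular for some $0<|l|\leq2N^4$ and $|l'|\leq2N^4$. If (a) fails, then $lq^n\equiv-l'z+w\pmod{P^t}$ for one of $(\#\cD)^t$ integers $w$. For each $w$ we apply Lemma \ref{arith} to $(z,w)$ with $B=P$. If (b) fails, we apply it to $(z,1)$ with $B=P^{i_r}$. Hence
$$\#\cE_z\leq N^{2\epsilon/3}+(2r_0+1)N^{\epsilon/3}\leq N^\epsilon .$$
Put $\cE=\cE_0$ and $\cE(m)=\cE_{q^m}$. Fix $m\notin\cE$ and $n\notin\cE(m)$, and write $\xi(\mathbf l)=lq^n+l'q^m$ for $\mathbf l=(l,l')\in\Z^2$. Then $\xi(\mathbf l)$ is regular for every non-zero $\mathbf l\in[-2N^4,2N^4]^2$. For these vectors, (a) gives
\begin{equation}\label{each}
\Phi(\xi(\mathbf l))\leq P^{-\delta}.
\end{equation}

Call a position $i$ \emph{major} for $\xi$ if $\|k\xi/P^i\|\leq Q/P^2$ for some $1\leq k\leq Q$, and \emph{minor} otherwise. We claim that a regular $\xi$ has a minor position in each of the $2r_0+1$ disjoint ranges $[i_r,ti_r]$. Otherwise, throughout one range there are fractions $b_i/k_i$ with $1\leq k_i\leq Q$ and $|\xi/P^i-b_i/k_i|\leq Q/P^2$. Since
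$$|b_i/k_i-Pb_{i+1}/k_{i+1}|\leq2Q/P<Q^{-2},$$
the number $\rho=P^ib_i/k_i$ does not depend on $i$. With $k=k_{ti_r}$ we get $k\rho\in P^{ti_r}\Z$ and $|k\xi-k\rho|\leq Q^2P^{i_r-2}\leq P^{i_r}$. This contradicts (b).

For $J\subset\{1,\ldots,D\}$, let $S_J$ be the set of $\mathbf l\in[-N^4,N^4]^2$ with $\{i:d_i(\xi(\mathbf l))\notin\cD'\}=J$. If $\#J>r_0$ then $\Phi(\xi(\mathbf l))\leq P^{-1}$ on $S_J$. Suppose that $\#J\leq r_0$. We show that any $S\subset S_J$ of positive affine dimension splits into at most $(\#\cD')^2$ parts of smaller affine dimension.

Choose a non-zero $\mathbf v\in S-S$. By the claim, $\xi(\mathbf v)$ has a minor position $i\geq2$ with $i,i-1\notin J$. Split $S$ according to $(d_i,d_{i-1})\in\cD'\times\cD'$. Every difference $\mathbf g$ of two elements of the same part satisfies $\|\xi(\mathbf g)/P^i\|\leq P^{-2}$. If a part had the same affine dimension as $S$, then Cramer's rule would give $k\mathbf v=k_1\mathbf g_1+k_2\mathbf g_2$ for two such differences, with integers $1\leq k\leq8N^8$ and $|k_1|,|k_2|\leq8N^8$. Then $\|k\xi(\mathbf v)/P^i\|\leq Q/P^2$, contrary to the choice of $i$.

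Splitting twice gives $\#S_J\leq(\#\cD')^4\leq P^{\delta/2}$. By \eqref{each}, the sum in the lemma is at most $2^DP^{-\delta/2}+9N^8/P$. So we can take $c_0=\delta$.
\end{proof}

\subsection{Integral estimates}

Call $f:\T\to[0,1]$ \emph{admissible} if it is a finite sum $\sum c_i\one_{J_i}$, where the $J_i$ are arcs, $c_i\geq0$ and $\sum c_i\leq N^2$. It will matter in Section 3 that the functions below may depend on all but the first $K$ digits of $x$.

\begin{lemma}\label{key}
For every $\epsilon\in(0,1)$ there exists $c>0$ with the following property. For each large $N$ there are an integer $K$ with $\log_pN\leq K\ll\log N$, a set $\cE$ of at most $N^\epsilon$ integers, and a set $G_N\subset[0,1)$, such that almost surely
\begin{equation}\label{event}
T^{-j}x\in G_N\quad\text{for all large $N$ and all }0\leq j\leq\log_pN .
\end{equation}
Moreover, let $f_{1,y},\ldots,f_{N,y}$ be admissible functions depending measurably on $y=T^Kx$. Put $\lambda_n(y)=\int_0^1f_{n,y}(u)\,du$ and $\Lambda=\sum_{n\leq N}\lambda_n$. Then
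\begin{equation}\label{first}
\int_{G_N}f_{n,y}(q^nx)\,d\mu\leq N^\epsilon\Big(\int\lambda_n\,d\mu+N^{-2}\Big)\qquad(n\notin\cE),
\end{equation}
\begin{equation}\label{second}
\mu\Big(x\in G_N:\Big|\sum_{n=1}^Nf_{n,y}(q^nx)-\Lambda(y)\Big|>N^{-c}\Lambda(y)+N^\epsilon\Big)\leq N^{-c}.
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma \ref{fourier} with $\epsilon/4$. We may assume that $c_0\leq\epsilon/4$. Let $G_N=G^L$ be given by Lemma \ref{dom} with $\eta=c_0/124$. Then $P^\eta\leq N^{c_0/4}$ and \eqref{event} holds.

Fix $y$, drop it from the notation, and let $|\sigma|\leq1$ be the mass of $\sigma=\sigma_y$. The indicator function of an arc has a majorant and a minorant that are trigonometric polynomials of degree at most $N^4$, each at $L^1$ distance at most $N^{-4}$ from it. These are Selberg's polynomials \cite[Chapter 1]{Mon2}. So there are polynomials $f_n^-\leq f_n\leq f_n^+$ of degree at most $N^4$ with $\int|f_n^\pm-f_n|\leq N^{-2}$. All their Fourier coefficients are bounded by $\lambda_n':=\lambda_n+N^{-2}$.

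Let $m\notin\cE$. By \eqref{Phi} and Lemma \ref{fourier},
\begin{equation}\label{mean}
\Big|\int f_m(q^mx)\,d\sigma-|\sigma|\lambda_m\Big|\leq N^{-2}+N^{-c_0}\lambda_m'.
\end{equation}
In particular this integral is at most $2\lambda'_m$, and \eqref{first} follows from \eqref{domineq}. Using the majorants when $n\notin\cE(m)$, and the bound $f_n\leq1$ otherwise, we also get
\begin{equation}\label{pair}
\int f_n(q^nx)f_m(q^mx)\,d\sigma\leq\begin{cases}(|\sigma|+N^{-c_0})\lambda_n'\lambda_m'&\text{if }n\notin\cE(m),\\2\lambda_m'&\text{if }n\in\cE(m).\end{cases}
\end{equation}
Put $S(x)=\sum_{n\notin\cE}(f_n(q^nx)-\lambda_n)$ and $\Theta=\Lambda+N^{\epsilon/2}$. When we expand $S^2$ and use \eqref{mean} and \eqref{pair}, the main terms cancel, leaving
$$\int S^2\,d\sigma\ll N^{-c_0}\Lambda^2+N^{\epsilon/4}(\Lambda+1)\ll N^{-c_0}\Theta^2 .$$
Thus $\sigma(|S|>N^{-c_0/8}\Theta)\ll N^{-3c_0/4}$, uniformly in $y$. By \eqref{domineq}, the set of $x\in G_N$ with $|S|>N^{-c_0/8}\Theta$ has $\mu$ measure $O(N^{-c_0/2})$. The terms with $n\in\cE$ contribute at most $N^{\epsilon/4}$ to the difference in \eqref{second}. So \eqref{second} holds with $c=c_0/8$.
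\end{proof}

\subsection{Completing the proof of Theorem \ref{main}}

Let $I_n$ be the closed arc with centre $x_n$ and radius $\psi(n)$.

\begin{proof}[Proof of Theorem \ref{main}]
Assume that $\epsilon<1$ and apply Lemma \ref{key} with $\epsilon/2$. Decreasing $c$, we may suppose that $c\leq\epsilon/2$. Let $N$ be a large power of $2$ and put $\Theta(M)=\Psi(M)+N^\epsilon$. For $M\leq N$, take $f_n=\one_{I_n}$ for $n\leq M$ and $f_n=0$ otherwise. Then \eqref{second} shows that
\begin{equation}\label{check}
|R(x,M)-\Psi(M)|\leq N^{-c}\Theta(M)
\end{equation}
for all $x\in G_N$ outside a set of measure at most $N^{-c}$.

Divide $\{1,\ldots,N\}$ into $O(N^{c/2}\log N)$ intervals, on each of which $\Theta$ varies by a factor of at most $1+N^{-c/2}$. By \eqref{event} and the Borel--Cantelli lemma, for almost every $x$ and every large power of two $N$, inequality \eqref{check} holds at both endpoints of every interval. Since $R(x,\cdot)$ and $\Psi$ are non-decreasing, it follows that
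$$|R(x,M)-\Psi(M)|\ll N^{-c/2}\Theta(M)\qquad(M\leq N).$$
Given $M$, choose $N$ with $N/2<M\leq N$. This proves the theorem with $c/2$ in place of $c$.
\end{proof}

\section{Proof of Theorem \ref{zeroone}}

The error term $N^\epsilon$ prevents us from applying \eqref{second} directly to targets of critical size. However, whether $q^nx$ hits its target is essentially decided by the first $n\log_pq+O(\log N)$ digits of $x$. We resample the last $O(\log N)$ of these without looking at the first $K$. This spreads the target into a function with a polynomially small supremum, to which \eqref{second} applies after rescaling.

\subsection{Preliminary lemmas}

Let $\epsilon$ be as in the relevant part of the theorem. We may assume that $\epsilon<1$. In this section $N$ runs through the large powers of $2$. Put
$$\ell=\Big\lfloor\frac\epsilon2\log_pN\Big\rfloor\qquad\text{and fix}\qquad0<\beta\leq\frac{\epsilon h}{40\log p}.$$
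Then $e^{-h\ell/2}\ll N^{-10\beta}$ and $\beta\leq\epsilon/40$. In part 3 we take $\beta$ so small that also $\kappa(\ell)\leq N^{-8\beta}$. Let $c,K,\cE,G_N$ be given by Lemma \ref{key} with $\beta$ in place of $\epsilon$. Put $s=\lfloor\gamma\log N\rfloor$, where the constant $\gamma>0$ is so small that
\begin{equation}\label{ssmall}
s\leq\log_pN,\qquad4s^2(epq)^s\leq N^\beta,\qquad2^s+1\leq N^{c/2}.
\end{equation}

Let $(J_n)$ be a sequence of arcs, possibly empty, with $|J_n|\ll n^{-\epsilon}$. Divide the integers in $(N/2,N]$ into consecutive intervals of length $s$, the last possibly shorter. We denote by $\mathcal I_r$ the interval with least element $r$. Sums over $r$ are taken over these least elements. For $0\leq j<s$ and $S\subset\{0,\ldots,s-1\}$, put
$$V_{r,j}=\{u\in\T:q^{n-r}p^ju\in J_n\text{ for some }n\in\mathcal I_r\},$$
$$U_{r,S}=\bigcup_{j\in S}V_{r,j},\qquad Z_r=\sum_{j=0}^{s-1}\one_{V_{r,j}},\qquad\Lambda_r=\sum_{n\in\mathcal I_r}|J_n|.$$

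\begin{lemma}\label{leb}
We have $|U_{r,S}|\gg\#S\,\Lambda_r$ and $\int_0^1(e^{Z_r(u)/4}-1)\,du\ll s\Lambda_r$.
\end{lemma}

\begin{proof}
Let $A,A'$ be coprime. Given $Au$, the $A$ possible values of $A'u$ are equally spaced. So $|\{u:Au\in J,\ A'u\in J'\}|\leq|J|(|J'|+1/A)$ for arcs $J,J'$, and symmetrically. Put $B_{n,j}=\{u:q^{n-r}p^ju\in J_n\}$. Cancelling the common factor of two multipliers, we get
$$|B_{n,j}\cap B_{n',j'}|\leq|J_n||J_{n'}|+(|J_n|+|J_{n'}|)\,2^{-(|n-n'|+|j-j'|)/2}.$$
By \eqref{ssmall} we have $s^2e^s\Lambda_r\leq1$. So the function $\sum_{n\in\mathcal I_r,\,j\in S}\one_{B_{n,j}}$ has mean $\#S\,\Lambda_r$ and second moment $O(\#S\,\Lambda_r)$. The first claim follows from the Cauchy--Schwarz inequality.

If $Z_r(u)\geq d\geq1$, then $u\in B_{n,j}\cap B_{n',j'}$ for some indices with $|j-j'|\geq d-1$. Hence $|\{Z_r\geq d\}|\ll(s\Lambda_r)^2+s\Lambda_r2^{-d/2}$. Multiply by $e^{d/4}$ and sum over $1\leq d\leq s$. Since $e^{1/4}<\sqrt2$, the second claim follows.
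\end{proof}

We now describe the resampling. For each $r$, let $m=m(r)$ be the least integer with $p^m\geq q^r$, and put $m'=m+\lceil4\log_pN\rceil$. For a word $w$ of length $m'-m$, let $x[w]$ be the number with digits $a_1^mw$ followed by zeros, and put
$$\pi_r(w)=\mu\big(a_{m+1}^{m'}=w\mid a_{K+1}^m\big).$$
Write $\tilde x_r=x[a_{m+1}^{m'}]$ for the truncation of $x$. By \eqref{ssmall},
\begin{equation}\label{trunc}
q^np^{j-m'}\leq N^{-3}\qquad(n\in\mathcal I_r,\ 0\leq j<s).
\end{equation}

The intervals $[m-K,m']$ have length $O(\log N)$. For each $N$ their left endpoints are $\asymp N$ and are separated by $\gg\log N$. So as $N$ and $r$ vary, each integer lies in boundedly many of them. Consequently
\begin{equation}\label{tele}
\sum_N\sum_r(b_{m-K}-b_{m'})<\infty\quad\text{for every bounded non-increasing sequence }(b_i).
\end{equation}

\begin{lemma}\label{entropy}
There are numbers $\Delta_r\geq0$ with $\sum_Ns^{-1}\sum_r\Delta_r<\infty$ such that, for every real function $Y$,
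$$\int Y(a_1^m,a_{m+1}^{m'})\,d\mu\leq\Delta_r+\int\sum_w\pi_r(w)\big(e^{Y(a_1^m,w)}-1\big)\,d\mu .$$
\end{lemma}

\begin{proof}
Let $\mu'$ give the word $a_1^mw$ probability $\mu[a_1^m]\pi_r(w)$. Let $\Delta_r$ be the relative entropy of the law of $a_1^{m'}$ with respect to $\mu'$. By Jensen's inequality,
$$\int Y\,d\mu\leq\Delta_r+\log\int e^Y\,d\mu'\leq\Delta_r+\int(e^Y-1)\,d\mu'.$$
Let $H$ denote Shannon entropy. The sequence $h_i=H(a_{i+1}\mid a_1^i)$ is bounded and non-increasing, and by stationarity
$$\Delta_r=H(a_{m+1}^{m'}\mid a_{K+1}^m)-H(a_{m+1}^{m'}\mid a_1^m)=\sum_{i=m}^{m'-1}(h_{i-K}-h_i)\ll s\,(h_{m-K}-h_{m'}).$$
Now apply \eqref{tele}.
\end{proof}

Call $w$ \emph{light} if its prefix of length $\ell$ has probability at most $N^{-4\beta}$ under $\pi_r$, and \emph{heavy} otherwise. Let $\cH_r$ be the event that $a_{m+1}^{m'}$ is heavy. The digits up to position $m$ determine a list of at most $N^{4\beta}$ prefixes of heavy words. By stationarity and \eqref{smb},
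\begin{equation}\label{heavy}
\mu(\cH_r)\leq N^{4\beta}e^{-h\ell/2}+\mu\big(\mu(a_1^\ell\mid\cP)>e^{-h\ell/2}\big)\to0,
\end{equation}
uniformly in $r$. In part 3 the same list gives the stronger bound
\begin{equation}\label{heavy2}
\mu(\cH_r)\leq N^{4\beta}\kappa(\ell)\leq N^{-4\beta}.
\end{equation}

\subsection{Integral estimates}

For $\phi:\T\to[0,\infty)$ put
$$\Pi_r\phi(x)=\sum_{w\text{ light}}\pi_r(w)\,\phi(q^rx[w]),\qquad\omega_r=\sum_{w\text{ light}}\pi_r(w).$$
Both are functions of $a_1^m$, and $\int\omega_r\,d\mu=1-\mu(\cH_r)$.

\begin{lemma}\label{pred}
There is a set $G_N^*\subset G_N$ with $\mu(G_N\setminus G_N^*)\leq N^{-c/2}$ on which
$$\Big|\sum_r\Pi_r\phi_r-\sum_r\omega_r\int_0^1\phi_r\Big|\leq\frac12\sum_r\omega_r\int_0^1\phi_r+N^{-\beta}$$
holds for the family $\phi_r=e^{Z_r/4}-1$, and for the family $\phi_r=\one_{U_{r,S}}$ for every $S$.
\end{lemma}

\begin{proof}
Fix one of these $2^s+1$ families. The sets $V_{r,j}$ are made up of at most $s^2(pq)^s$ arcs in total. Cutting at their endpoints and using \eqref{ssmall}, we can write $\phi_r$ as a non-negative combination of indicator functions of arcs of length $O(N^{-\epsilon})$, with coefficients summing to at most $N^\beta$.

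The number $t_w=q^r(x[w]-x)$, the weight $\pi_r(w)$, and whether $w$ is light depend only on $w$ and $y=T^Kx$. So $\Pi_r\phi_r(x)=f_{r,y}(q^rx)$, where
$$f_{r,y}(u)=\sum_{w\text{ light}}\pi_r(w)\phi_r(u+t_w),\qquad\int_0^1f_{r,y}=\omega_r\int_0^1\phi_r .$$
The points $t_w$ for which $w$ has a given prefix of length $\ell$ lie in a half-open arc of length $q^rp^{-m-\ell}\gg N^{-\epsilon/2}$. These arcs are disjoint because $q^rp^{-m}\leq1$. An arc of length $O(N^{-\epsilon})$ meets at most two of them. Hence $f_{r,y}\leq2N^{\beta}N^{-4\beta}\leq N^{-2\beta}$, and $N^{2\beta}f_{r,y}$ is admissible.

Apply \eqref{second} to these rescaled functions, using the zero function at all other indices. The required inequality then holds on $G_N$ outside a set of measure $N^{-c}$. Summing over the families and using \eqref{ssmall} completes the proof.
\end{proof}

\subsection{Completing the proof of Theorem \ref{zeroone}}

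\begin{proof}[Proof of part 1]
Put $\lambda_n=\min\{\psi(n),n^{-\epsilon}\}$. Let $J_n$ be the arc with centre $x_n$ and length $\lambda_n$ if $\lambda_n\geq n^{-2}$, and let it be empty otherwise. Then $\sum|J_n|=\infty$, and for $n\leq N$ the $N^{-3}$ neighbourhood of $J_n$ lies in $I_n$.

Suppose that $\mu(W_q(\psi,\mathbf x))<1$. Then for some $n_0$ the set
$$X=\{x\in[0,1):q^nx\notin I_n\text{ for all }n\geq n_0\}$$
has measure $\rho>0$. Let $X(i)$ be the union of those intervals $[vp^{-i},(v+1)p^{-i})$, $v\in\Z$, that meet $X$. These sets decrease with $i$. Put
$$S(x)=\{0\leq j<s:T^jx\in X\},\qquad S_r(x)=\{0\leq j<s:T^jx\in X(m-j)\}.$$
Then $S(x)\subset S_r(x)$, and $S_r(x)$ depends only on $a_1^m$. Let $E_r$ be the event that $q^r\tilde x_r\in U_{r,S_r(x)}$.

If $E_r$ occurs, then $q^np^j\tilde x_r\in J_n$ for some $n\in\mathcal I_r$ and $j\in S_r(x)$. By \eqref{trunc}, every point $x'$ with the same first $m'-j$ digits as $T^jx$ satisfies $q^nx'\in I_n$. So $T^jx\in X(m-j)\setminus X(m'-j)$. Since $s\leq K$, invariance gives
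$$\mu(E_r)\leq s\big(\mu(X(m-K))-\mu(X(m'))\big).$$
By \eqref{tele} and Lemma \ref{entropy},
\begin{equation}\label{finite}
\sum_N\frac1s\sum_r\big(\mu(E_r)+\Delta_r\big)<\infty .
\end{equation}

Now apply Lemma \ref{entropy} with $Y(a_1^m,w)=-\one_{U_{r,S_r(x)}}(q^rx[w])$. Discarding the heavy words and replacing $S_r(x)$ by $S(x)$, we get
$$\mu(E_r)+\Delta_r\geq(1-e^{-1})\int\big(\Pi_r\one_{U_{r,S(x)}}\big)(x)\,d\mu .$$
Sum over $r$ and restrict the integral to $G_N^*$. Lemmas \ref{pred} and \ref{leb} give
$$\sum_r\big(\mu(E_r)+\Delta_r\big)+N^{-\beta}\gg\sum_r\Lambda_r\int_{G_N^*}\omega_r\,\#S(x)\,d\mu .$$
We have $\#S(x)\leq s$ and $\int\#S(x)\,d\mu=\rho s$. Since $\mu(G_N^*)\to1$ and \eqref{heavy} holds, each integral on the right is at least $\rho s/2$ for large $N$. Dividing by $s$ and summing over $N$, we deduce from \eqref{finite} that $\sum|J_n|<\infty$. This is a contradiction.
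\end{proof}

For the remaining parts, let $A_N$ be the set of $x$ such that $q^nx\in I_n$ for some $N/2<n\leq N$. We must show that almost every $x$ lies in only finitely many $A_N$.

\begin{proof}[Proof of part 2]
Let $G_N'$ be the set on which $\mu(a_1^\ell\mid a_{\ell+1}^\infty)\leq e^{-h\ell/2}$. By \eqref{smb} and \eqref{event}, almost every $x$ lies in $G_N\cap G_N'$ for all large $N$.

Let $N/2<n\leq N$, so that $|I_n|<p^{-\ell}$. Given $T^\ell x$, the $p^\ell$ possible values of $q^nx$ are equally spaced, so at most one lies in $I_n$. Hence $\mu(x\in G_N':q^nx\in I_n)\leq e^{-h\ell/2}\ll N^{-10\beta}$. Using this for $n\in\cE$, and \eqref{first} for the other $n$, we get
$$\mu(A_N\cap G_N\cap G_N')\ll N^{-9\beta}+N^{\beta-1}+N^\beta\sum_{N/2<n\leq N}\psi(n).$$
This is summable over $N$ because $\beta<\epsilon$. The Borel--Cantelli lemma completes the proof.
\end{proof}

\begin{proof}[Proof of part 3]
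Let $J_n$ be the closed arc with centre $x_n$ and radius $\psi(n)+n^{-2}$. Then $\sum|J_n|<\infty$, and by \eqref{trunc}
\begin{equation}\label{columns}
\#\{0\leq j<s:T^jx\in A_N\}\leq\sum_rZ_r(q^r\tilde x_r).
\end{equation}

We first remove the heavy words. Let $\mathcal B_N$ be the union over $r$ of the events $\cH_r\cap\{Z_r(q^r\tilde x_r)>0\}$. Both $\cH_r$ and $\tilde x_r-x$ depend only on $T^Kx$. So for $r\notin\cE$ we can apply \eqref{first} to $\one_{\cH_r}$ times a translate of $\one_{\{Z_r>0\}}$. For $r\in\cE$ we simply use the bound on $\mu(\cH_r)$. By \eqref{heavy2},
$$\mu(G_N\cap\mathcal B_N)\leq N^\beta\sum_r\big(N^{-4\beta}s\Lambda_r+N^{-2}\big)+N^{-3\beta}\ll N^{-2\beta}.$$
Put $G_N^{**}=G_N^*\setminus\mathcal B_N$, and let $\Omega_N$ be the event that $T^{-j}x\in G_N^{**}$ for all $0\leq j<s$. By \eqref{event}, Lemma \ref{pred} and the Borel--Cantelli lemma, almost surely $\Omega_N$ occurs for all large $N$.

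Put $F_r=\Pi_r(e^{Z_r/4}-1)$. By Lemmas \ref{pred} and \ref{leb} there is a number
$$B_N\ll s\sum_{N/2<n\leq N}|J_n|+N^{-\beta}$$
such that $\sum_rF_r\leq B_N$ on $G_N^*$. Let $\chi_r$ be the indicator function of the event $\sum_{r'\leq r}F_{r'}\leq B_N$. It depends only on $a_1^{m(r)}$ and equals $1$ on $G_N^*$. Moreover $\sum_r\chi_rF_r\leq B_N$ everywhere.

Apply Lemma \ref{entropy} with $Y(a_1^m,w)=\chi_rZ_r(q^rx[w])/4$ for light $w$, and $Y=0$ for heavy $w$. On $G_N^{**}$ the value of $Y$ at the true word is $Z_r(q^r\tilde x_r)/4$. Therefore
$$\frac14\int_{G_N^{**}}\sum_rZ_r(q^r\tilde x_r)\,d\mu\leq\sum_r\Big(\Delta_r+\int\chi_rF_r\,d\mu\Big)\leq\sum_r\Delta_r+B_N .$$
By invariance and \eqref{columns},
$$\mu(A_N\cap\Omega_N)\leq\frac1s\sum_{j=0}^{s-1}\mu\big(G_N^{**}\cap T^{-j}A_N\big)\leq\frac4s\Big(\sum_r\Delta_r+B_N\Big).$$
The right hand side is summable over $N$. By the Borel--Cantelli lemma, almost every $x$ lies in only finitely many $A_N$.
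\end{proof}

\end{document}
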